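\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{remark}[defi]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title{Uniqueness without entropy for the Landau--Coulomb equation,\\ and the sharp exponent $6/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We find the exact Lebesgue exponent for weak-strong uniqueness in the space-homogeneous Landau equation with Coulomb interactions. Every non-negative distributional solution in $L^2_tL^{6/5}_v$ coincides with the smooth solution that has the same initial data. The data may be any density in $L^{p}$, $p>3/2$, with enough moments. No entropy inequality, no regularity and no moment is asked of the weak solution. The proof replaces relative entropy by a maximum principle for the energy contained in balls. The exponent is sharp: below $6/5$, where the collision integral is read as a principal value, any two positive Schwartz densities with the same mass, momentum and energy are joined by a positive solution, and uniqueness fails even among solutions with strictly decreasing entropy.
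\end{abstract}

\section{Introduction}

\subsection{Background and main results}

We study the Landau--Coulomb equation for a probability density $f_t$ on $\R^3$:
\begin{equation}
\label{eq:landau}
\partial_tf_t(v)=\nabla_v\cdot\int_{\R^3}a(v-w)(\nabla_v-\nabla_w)f_t(v)f_t(w)\,dw,
\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\end{equation}
Once all derivatives are moved onto a test function $\varphi$, the equation reads
\begin{equation}
\label{eq:weak}
\int\varphi f_t-\int\varphi f_0=\frac12\int_0^t\iint\cL\varphi(v,w)\,f_{t'}(v)f_{t'}(w)\,dv\,dw\,dt',
\end{equation}
where
$$\cL\varphi(v,w)=a(v-w):\big(\nabla^2\varphi(v)+\nabla^2\varphi(w)\big)-4\,\frac{(v-w)\cdot(\nabla\varphi(v)-\nabla\varphi(w))}{|v-w|^3}.$$
The kernel $\cL\varphi$ has the size of $|v-w|^{-1}$. The integral in \eqref{eq:weak} thus converges absolutely when the Coulomb energy
$$\cE(f_t)=\iint\frac{f_t(v)f_t(w)}{|v-w|}\,dv\,dw$$
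is integrable in time, and we then speak of a \emph{weak solution} (Definition \ref{def:sol}). By the Hardy--Littlewood--Sobolev inequality, $\cE(f)\le C\|f\|_{L^{6/5}}^2$. The natural Lebesgue class for \eqref{eq:weak} is therefore $L^2_tL^{6/5}_v$.

Tabary \cite{Tab} proved a weak-strong uniqueness principle for Villani's H-solutions, that is, for weak solutions which also satisfy the entropy production inequality for $H(f)=\int f\ln f$. This inequality is the admissibility criterion on which the relative entropy method rests. He asked how little regularity is needed to exclude pathological solutions, and whether the control of mass, energy, entropy and entropy production suffices. We answer the first question in the scale of Lebesgue spaces. It turns out that no admissibility criterion is needed.

Our only condition on the strong solution concerns the mass of balls. For $\alpha>0$ and a density $f$, let
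\begin{equation}
\label{eq:morrey}
[f]_\alpha:=\sup_{x\in\R^3}\ \sup_{0<r\le1/2}\ \frac{\jap{x}^2}{r^{1+\alpha}}\int_{B(x,r\jap{x})}f .
\end{equation}
We denote by $\cM$ the set of probability densities with $[f]_\alpha<\infty$ for some $\alpha>0$. It contains the densities bounded by $C\jap{v}^{-5}$. It also contains (Section \ref{ssec:conclusion}) those which satisfy
\begin{equation}
\label{eq:data}
f\in L^{p_0},\quad \jap{v}^kf\in L^1,\qquad\text{for some }\ \frac32<p_0\le3\ \text{ and }\ k>\frac{9(p_0-1)}{2p_0-3}.
\end{equation}

\begin{theorem}[Uniqueness]
\label{thm:unique}
Let $f$ and $g$ be weak solutions of \eqref{eq:landau} on $[0,T]$ which belong to $L^p((0,T)\times\R^3)$ for some $p>1$. This covers in particular all solutions of \eqref{eq:weak} in $L^2([0,T],L^{6/5})$. Suppose that $f_0=g_0\in\cM$.
\begin{itemize}
\item There exists $\tau>0$ such that $f=g$ on $[0,\tau]$.
\item If $g_t\in\cM$ for every $t\in[0,T)$, then $f=g$ on $[0,T]$.
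\end{itemize}
\end{theorem}

With the known existence theory, this gives unconditional global uniqueness.

\begin{cor}
\label{cor:global}
Let $f_0$ be a probability density satisfying \eqref{eq:data}. There is exactly one weak solution in $L^2_{\rm loc}([0,\infty),L^{6/5})$ with initial data $f_0$. It is an H-solution and it is smooth for $t>0$.
\end{cor}

For such data the H-theorem is thus a consequence of the bare formulation \eqref{eq:weak}. In the same way, a weak solution in $L^2_tL^{6/5}_v$ which satisfies \eqref{eq:data} at one single time is smooth at all later times.

Below $L^{6/5}$ the integral in \eqref{eq:weak} need not converge absolutely. It can still be defined by removing the region $|v-w|\le\eps$ and letting $\eps\to0$, which leads to \emph{principal value solutions} (Definition \ref{def:sol}). In $L^2_tL^{6/5}_v$ they are the same as weak solutions. For any smaller exponent they can follow an arbitrary path.

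\begin{theorem}[Flexibility]
\label{thm:flex}
Let $(g_t)_{t\in[0,T]}$ be a $C^1$ curve in the Schwartz space, made of positive probability densities with constant momentum and energy. Let $\delta>0$, and let $\omega:(0,\infty)\to(0,1]$ be continuous with $\omega(0^+)=0$. There exists a positive principal value solution $f$ of \eqref{eq:landau}, with the same momentum and energy as $g$, such that:
\begin{itemize}
\item (Path) $f_0=g_0$, $f_T=g_T$ and $\sup_t\|f_t-g_t\|_{L^1}\le\delta$.
\item (Integrability) $f\in C^1([0,T],L^p)$ for every $1\le p<6/5$, and
$$\sup_{t\in[0,T]}\iint\frac{\omega(|v-w|)}{|v-w|}f_t(v)f_t(w)\,dv\,dw<\infty.$$
\item (Entropy) The function $t\mapsto H(f_t)-H(g_t)$ has norm at most $\delta$ in $C^1([0,T])$.
\end{itemize}
\end{theorem}

\begin{remark}
The curve $g$ is not assumed to solve any equation. Taking a segment, we can join any two positive Schwartz densities with the same conserved quantities. For instance, a solution can leave a Maxwellian.

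If $g_0$ is not Maxwellian, let $M$ be the Maxwellian with the same conserved quantities, and let $g_t=g_0+\lambda\frac tT(M-g_0)$ with $0<\lambda<1$. Along the segment from $g_0$ to $M$ the entropy is strictly convex, with its minimum at $M$. The difference quotients of $H(g_t)$ are therefore bounded above by a negative constant. For $\delta$ small we obtain, as $\lambda$ varies, infinitely many solutions starting from $g_0$ with strictly decreasing entropy.
\end{remark}

\begin{remark}
Since $\omega$ may vanish arbitrarily slowly, Theorem \ref{thm:unique} fails under the slightest weakening of the finiteness of the Coulomb energy. The solutions just described are not H-solutions.
\end{remark}

Let us also say what is not proved here. The class $\cM$ is subcritical, like $L^{p_0}$ with $p_0>3/2$, and we do not address data which only have finite mass, energy and entropy. We do not know whether the assumption $f\in L^p$ for some $p>1$ can be dropped from Theorem \ref{thm:unique}. Finally, unlike \cite{Tab}, we treat only the Coulomb case and give no stability estimate in relative entropy.

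\subsection{Review of the literature and discussion}

\noindent\textbf{Existence and uniqueness.} H-solutions were constructed by Villani \cite{Vil}. Desvillettes \cite{Des} showed that they satisfy \eqref{eq:weak} and that $\jap{v}^{-3}f\in L^1_tL^3_v$. Since
\begin{equation}
\label{eq:Hsol}
\|f\|_{L^{6/5}}\le\|\jap{v}f\|_{L^1}^{3/4}\,\|\jap{v}^{-3}f\|_{L^3}^{1/4},
\end{equation}
they are covered by Theorem \ref{thm:unique}. Global smooth solutions were obtained by Guillen and Silvestre \cite{GS}, and for rough data in \cite{GGL,Ji,DGGL}. The moment condition in \eqref{eq:data} is that of the local theory of Golding and Loher \cite{GL}.

Uniqueness is known in $L^1_tL^\infty_v$ \cite{Fou}, in $L^\infty_tL^p_v$ with $p>3/2$ under qualitative regularity assumptions \cite{CG}, and under Prodi--Serrin conditions \cite{ABDL,GL}. Critical classes are reached in \cite{HJL,GSun}. These last results allow rougher data than ours. However, all of them ask that \emph{both} solutions lie in a critical or subcritical space, and the same is true of the recent theorem \cite{Wang} for the inhomogeneous equation. In \cite{Tab} one solution may be any H-solution with enough moments, while the other is classical and its logarithmic derivatives grow at most polynomially. To our knowledge, Theorem \ref{thm:unique} is the first uniqueness result for \eqref{eq:landau} in a supercritical class with no entropy inequality.

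\medskip
\noindent\textbf{Wild solutions.} The analogue of Theorem \ref{thm:unique} for the Navier--Stokes equations is false. The solutions of Buckmaster and Vicol \cite{BV} lie in $C_tL^2_x$, where the nonlinearity is integrable, and they are not unique. Gualdani and Sun \cite{GSun} pointed out that a similar phenomenon might occur for \eqref{eq:landau}. For data in $\cM$, Theorem \ref{thm:unique} excludes it, and the sign of $f$ is essential in the proof.

Theorem \ref{thm:flex} is an $h$-principle in the sense of \cite{DS}. Its proof borrows from convex integration the idea of cancelling an error by the self-interaction of a concentrated perturbation. Solutions whose nonlinearity is only defined through cut-offs go back to Christ \cite{Chr}, and were constructed for Navier--Stokes in \cite{ABGN,CH}. The closest precedent of our dichotomy is the sharp rigidity/flexibility threshold obtained by Gismondi, Golding and Novack \cite{GGN} for the isotropic Landau equation, the model in which $a$ is replaced by a scalar kernel.

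\medskip
\noindent\textbf{A maximum principle for weak solutions.} A weak solution could contain tiny dense clusters, inside which the collision integral is out of control. We test the equation against $(R^2-|v-x|^2)_+$. This function is a collision invariant on each side of the sphere $|v-x|=R$, so it does not see the internal collisions of a cluster which misses the sphere. If the resulting function of $R$ is touched from above by a smooth barrier, thin shells around the sphere carry little mass. The maximum principle thus selects by itself the spheres which miss the clusters. This leaves a logarithmic divergence, due to thin filaments crossing the sphere. The $L^p$ assumption makes their contribution exponentially small, and an iteration of De Giorgi type removes it.

Barriers for the mass of balls were used by Gualdani and Guillen \cite{GG} for radial solutions. We reach almost every radius by averaging over a family of barriers, in the spirit of the contact set arguments of Aleksandrov, Krylov, Tso and Jensen \cite{Tso,Jen}. Once $[f_t]_\alpha$ is bounded, we compare two solutions in $\dot H^{-2}$. This last step adapts the $H^{-2}$ estimate of Gualdani and Sun \cite{GSun} to the class $\cM$.

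\subsection{Definitions and notation}

We write $\jap{v}=\sqrt{1+|v|^2}$ and $f(B)=\int_Bf$. We set
$$A[f]=a*f,\qquad V[f]=|\cdot|^{-1}*f,$$
so that $0\le A[f]\le V[f]\,I$ when $f\ge0$. For $\eps\ge0$, let
$$\langle Q_\eps(f),\varphi\rangle=\frac12\iint_{|v-w|>\eps}\cL\varphi(v,w)f(v)f(w)\,dv\,dw .$$
With $\|\cdot\|$ the operator norm of matrices and $[v,w]$ the segment from $v$ to $w$,
\begin{equation}
\label{eq:Lbound}
|\cL\varphi(v,w)|\le\frac{8}{|v-w|}\sup_{[v,w]}\|\nabla^2\varphi\| .
\end{equation}

\begin{defi}
\label{def:sol}
Let $(f_t)_{t\in[0,T]}$ be a jointly measurable family of probability densities, continuous in $t$ for the weak convergence of measures. It is a \emph{principal value solution} if, for all $\varphi\in C_c^\infty(\R^3)$ and $t\in[0,T]$,
$$\int\varphi f_t-\int\varphi f_0=\lim_{\eps\to0}\int_0^t\langle Q_\eps(f_{t'}),\varphi\rangle\,dt'.$$
It is a \emph{weak solution} if in addition $\int_0^T\cE(f_t)\,dt<\infty$.
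\end{defi}

By \eqref{eq:Lbound} and dominated convergence, a weak solution satisfies \eqref{eq:weak} for every smooth $\varphi$ which is bounded together with its first two derivatives. The family $(f_t)$ is compact, hence tight, so there is $R_0$ such that
\begin{equation}
\label{eq:tight}
f_t(B(0,R_0))\ge\tfrac34\qquad\text{for all }t\in[0,T].
\end{equation}

Section \ref{sec:max} contains the maximum principle. In Section \ref{sec:unique} we deduce Theorem \ref{thm:unique} and Corollary \ref{cor:global}. Section \ref{sec:flex}, which is independent of the other two, proves Theorem \ref{thm:flex}.

\section{Weak solutions do not concentrate}
\label{sec:max}

\subsection{Setup}

The goal of this section is the following statement.

\begin{prop}
\label{prop:morrey}
Let $f\in L^p((0,T)\times\R^3)$, with $p>1$, be a weak solution such that $[f_0]_\alpha<\infty$ for some $\alpha\in(0,\frac13]$. Then there is $\tau>0$ such that $\sup_{t\le\tau}[f_t]_\alpha<\infty$.
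\end{prop}

By interpolation with $L^1$ we may assume $p\le2$. We set
$$q=\frac{3+\alpha}2,\qquad\Lambda=4[f_0]_\alpha,$$
and we note that $q-1\le\frac23$. Throughout the section we fix a center $x\in\R^3$ and write
$$L=\jap{x},\qquad\sigma(v)=\frac{|v-x|^2}{L^2}.$$
All constants may depend on $\alpha$, $p$, $\Lambda$, $R_0$ and $\|f\|_{L^p((0,T)\times\R^3)}$. They never depend on $x$, $t$ or $\tau$.

For $F\ge0$ let $\cS_s(F)=\int_{\{\sigma=s\}}F\,|\nabla\sigma|^{-1}dS$. In polar coordinates,
$$\int\chi(\sigma(v))F(v)\,dv=\int_0^\infty\chi(s)\,\cS_s(F)\,ds .$$
The quantities we follow are
$$m_t(s)=L^2f_t\big(B(x,L\sqrt s)\big),\qquad U_t(s)=\int_0^sm_t=\int\big(L^2s-|v-x|^2\big)_+f_t(v)\,dv .$$
The function $m_t$ is non-decreasing and absolutely continuous, with $m_t'(s)=L^2\cS_s(f_t)$ for almost every $s$. The function $U$ is continuous in $(t,s)$, convex and $C^1$ in $s$, and $U_t(0)=0$. We want to show that $U_t(s)\le2\Lambda s^q$ for short times. The weak formulation gives this up to an additive error.

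\begin{lemma}
\label{lem:coarse}
For $t\in[0,T]$ and $s\in[0,\frac1{16}]$, we have $U_t(s)\le\Lambda s^q+C\int_0^t\cE(f_{t'})\,dt'$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(B(0,2))$ take values in $[0,1]$ and equal $1$ on $B(0,1)$. Let $R=L\sqrt s$ and $\varphi=R^2\psi((\cdot-x)/R)$. The Hessian of $\varphi$ is bounded independently of $R$ and $x$. By \eqref{eq:weak} and \eqref{eq:Lbound},
$$U_t(s)\le\int\varphi f_t\le R^2f_0(B(x,2R))+C\int_0^t\cE(f_{t'})\,dt'.$$
The first term is at most $s\,(2\sqrt s)^{1+\alpha}[f_0]_\alpha\le\Lambda s^q$.
\end{proof}

\subsection{The flux of energy through a sphere}

Define the non-negative functions
\begin{align*}
J_t(s)&=4L^{-2}\,\cS_s\big((v-x)\cdot A[f_t](v)(v-x)\,f_t\big),\\
K_t(s)&=4\iint_{\sigma(v)<s<\sigma(w)}\frac{|w-x|^2-|v-x|^2}{|v-w|^3}f_t(v)f_t(w)\,dv\,dw .
\end{align*}
Since $A[f_t]\le V[f_t]I$, we have
\begin{equation}
\label{eq:Jbound}
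J_t(s)\le4s\,\cS_s\big(V[f_t]f_t\big).
\end{equation}

\begin{lemma}
\label{lem:flux}
Let $Y=L^1((0,\frac1{16}),\frac{ds}s)$. Then $J$ and $K$ belong to $L^1([0,T],Y)$, and for all $t$,
\begin{equation}
\label{eq:flux}
U_t=U_0+\int_0^t(J_{t'}-K_{t'})\,dt'\qquad\text{in }Y.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty((0,\infty))$ be non-negative. Set $\phi(y)=\int\chi(s)(s-y)_+ds$ and $\varphi=L^2\phi(\sigma)$. Then $\varphi\in C_c^\infty(\R^3)$, $\int\varphi f_t=\int\chi U_t$, and since $\phi''=\chi$,
$$\nabla\varphi=2\phi'(\sigma)(v-x),\qquad\nabla^2\varphi=2\phi'(\sigma)I+4L^{-2}\chi(\sigma)(v-x)^{\otimes2}.$$
Write $z=v-w$. The trace of $a(z)$ is $2/|z|$, and
$$|z|^2-2z\cdot(v-x)=|w-x|^2-|v-x|^2=-\big(|z|^2+2z\cdot(w-x)\big).$$
Hence
\begin{align*}
\cL\varphi(v,w)={}&4L^{-2}a(z):\Big(\chi(\sigma(v))(v-x)^{\otimes2}+\chi(\sigma(w))(w-x)^{\otimes2}\Big)\\
&-4\,\frac{|w-x|^2-|v-x|^2}{|z|^3}\int_{\sigma(v)}^{\sigma(w)}\chi(s)\,ds .
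\end{align*}
The first line is bounded by a multiple of $|z|^{-1}$. By \eqref{eq:Lbound} so is the second, and we may integrate them separately. By symmetry in $(v,w)$ we find $\langle Q_0(f_t),\varphi\rangle=\int\chi\,(J_t-K_t)\,ds$. As $\chi$ is arbitrary, for each $t$ the identity \eqref{eq:flux} holds at almost every $s$.

By \eqref{eq:Jbound}, $\|J_t\|_Y\le4\cE(f_t)$. Finally $\int_0^TK_t\,dt\le U_0+\int_0^TJ_t\,dt$ and $U_0(s)\le L^2s$, so that $K\in L^1([0,T],Y)$.
\end{proof}

\subsection{The flux at a contact point}

We say that $s>0$ is a \emph{contact point} at time $t$ and level $\theta$ if it maximizes $s'\mapsto U_t(s')-\theta s'^q$ over $[0,\frac1{16}]$. We show that at such a point $K$ dominates $J$, up to an error which only involves very small scales. For $0<r\le1$, let
$$E_r[f_t](v)=\int_0^r\min\Big(1,\frac{f_t(B(v,\rho))}\rho\Big)\frac{d\rho}\rho .$$
The next lemma is the only place where the $L^p$ assumption enters.

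\begin{lemma}
\label{lem:error}
We have $\int E_r[f_t]\,f_t\,dv\le Cr^{2(p-1)}\|f_t\|_{L^p}^p$.
\end{lemma}

\begin{proof}
We use $\min(1,y)\le y^{p-1}$. By H\"older's and Young's inequalities,
$$\int\Big(\frac{f_t(B(v,\rho))}{\rho}\Big)^{p-1}f_t(v)\,dv\le\rho^{1-p}\|f_t*\mathbf 1_{B(0,\rho)}\|_{L^p}^{p-1}\|f_t\|_{L^p}\le C\rho^{2(p-1)}\|f_t\|_{L^p}^p .$$
It remains to integrate against $d\rho/\rho$.
\end{proof}

\begin{lemma}
\label{lem:contact}
There are constants $s_0\in(0,\frac1{16})$ and $c>0$ with the following property. Let $s\le s_0$ be a contact point at time $t$ and level $\theta\in[\Lambda,2\Lambda]$. Suppose that $m_t$ is differentiable at $s$, with $m_t'(s)=L^2\cS_s(f_t)$. Then, whenever $\exp(-cs^{-\alpha/2})\le r\le1$,
$$J_t(s)-K_t(s)\le4s\,\cS_s\big(E_r[f_t]f_t\big).$$
\end{lemma}

\begin{proof}
We omit the time index and set $R=L\sqrt s$. We require $800s_0\le\frac1{16}$, and $s_0$ will be reduced further below.

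\medskip
\textit{Step 1: consequences of contact.} For all $s'\in[0,\frac1{16}]$ we have
\begin{equation}
\label{eq:touch}
U(s')-U(s)\le\theta(s'^q-s^q).
\end{equation}
The first and second order conditions are $m(s)=q\theta s^{q-1}$ and $m'(s)\le q(q-1)\theta s^{q-2}$. Thus
\begin{equation}
\label{eq:second}
s\,m'(s)\le\tfrac23\,m(s).
\end{equation}
Let $0<y\le s/4$. Adding \eqref{eq:touch} at $s'=s\pm2y$, we get
$$y\big(m(s+y)-m(s-y)\big)\le U(s+2y)-2U(s)+U(s-2y)\le Cy^2s^{q-2}.$$
Taking $s'=800s$, we also get $400s\,m(400s)\le U(800s)-U(s)\le Cs^q$.

Let $f^\flat=f\mathbf 1_{B(x,20R)}$. The last bound says that
\begin{equation}
\label{eq:flatmass}
f^\flat(\R^3)\le CL^{-2}s^{q-1}=CL^{-3}s^{\alpha/2}R .
\end{equation}
Let now $|v-x|=R$. If $\rho\le R/12$, the ball $B(v,\rho)$ lies in the shell $\{|\sigma-s|\le y\}$ with $y=3s\rho/R\le s/4$. Its mass is therefore at most $CL^{-2}ys^{q-2}\le CL^{-3}s^{\alpha/2}\rho$. For larger $\rho$ we use \eqref{eq:flatmass}. In both cases,
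\begin{equation}
\label{eq:linear}
f^\flat(B(v,\rho))\le\kappa\min(\rho,R),\qquad\text{where }\kappa=C_1L^{-3}s^{\alpha/2}.
\end{equation}
We take $s_0$ so small that $\kappa\le1$ and $f^\flat(\R^3)\le\frac14$.

\medskip
\textit{Step 2: the potential on the sphere.} Let
$$P=\int_{|w-x|\ge20R}\frac{f(w)}{|w-x|}\,dw .$$
By \eqref{eq:tight}, the set $B(0,R_0)\setminus B(x,20R)$ has mass at least $\frac12$. Hence $P\ge c_0/L$, with $c_0=1/(2R_0+2)$. For $|v-x|=R$ we split the following integral at $\rho=r$ and $\rho=L$, and use \eqref{eq:linear}:
\begin{align*}
V[f^\flat](v)=\int_0^\infty\frac{f^\flat(B(v,\rho))}{\rho}\,\frac{d\rho}\rho
&\le E_r[f](v)+\kappa\ln\frac Lr+\kappa\\
&\le E_r[f](v)+\frac{C_1}L\big(s_0^{\alpha/2}+c\big).
\end{align*}
We fix $s_0$ and $c$ so that $C_1(s_0^{\alpha/2}+c)\le c_0/10$. The last term is then at most $P/10$. Moreover $V[f-f^\flat](v)\le\frac{20}{19}P$. Altogether,
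\begin{equation}
\label{eq:pot}
V[f](v)\le\tfrac65P+E_r[f](v)\qquad\text{for }|v-x|=R.
\end{equation}

\medskip
\textit{Step 3: comparison of $J$ and $K$.} By \eqref{eq:Jbound}, \eqref{eq:pot} and \eqref{eq:second},
$$J(s)\le\tfrac{24}5L^{-2}s\,m'(s)P+4s\,\cS_s(E_r[f]f)\le\tfrac{16}5L^{-2}m(s)P+4s\,\cS_s(E_r[f]f).$$
The integrand of $K$ is non-negative, so we may keep only the region $|w-x|\ge20R$. There, for $|v-x|<R$,
$$\frac{|w-x|^2-|v-x|^2}{|v-w|^3}\ge\frac{399}{400}\Big(\frac{20}{21}\Big)^3\frac1{|w-x|}\ge\frac4{5|w-x|}.$$
Hence $K(s)\ge\frac{16}5L^{-2}m(s)P$, and the lemma follows.
\end{proof}

\subsection{Averaging over the barriers and iteration}

Equation \eqref{eq:flux} only holds for almost every $s$, so it cannot be evaluated at one given contact point. We get around this by averaging over the level. Fix $\tau\in(0,T]$ and let
$$d(t,\theta)=\max_{0\le s\le1/16}\big(U_t(s)-\theta s^q\big)\ge0,\qquad D(\theta)=\sup_{t\le\tau}d(t,\theta).$$
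Both are non-increasing in $\theta$.

\begin{lemma}
\label{lem:step}
Let $\Lambda\le\theta_0<\theta_0+2\eta\le2\Lambda$. If $D(\theta_0)\le\eta s_0^q$, then
$$D(\theta_0+2\eta)\le C\eta^{-3}D(\theta_0)^2 .$$
\end{lemma}

\begin{proof}
We may assume $D(\theta_0)>0$. Set
$$s_*=\big(D(\theta_0)/\eta\big)^{1/q}\le s_0,\qquad r=\exp(-cs_*^{-\alpha/2}),\qquad\Theta=[\theta_0+\eta,\theta_0+2\eta].$$
For $t\le\tau$, let $\Gamma_t$ be the set of contact points at time $t$ with level in $\Theta$. It is closed in $(0,\frac1{16}]$. If $s\in\Gamma_t$ has level $\theta$, then $0\le U_t(s)-\theta s^q\le D(\theta_0)-\eta s^q$. Thus $\Gamma_t\subset(0,s_*]$, and Lemma \ref{lem:contact} applies with this $r$ at almost every point of $\Gamma_t$.

\medskip
\textit{Step 1: the contact points are spread out.} Fix $t\le\tau$. For $\theta\in\Theta$, let $S_t(\theta)\ge0$ be the smallest maximizer in the definition of $d(t,\theta)$. Let $\theta<\theta'$, $S=S_t(\theta)$ and $S'=S_t(\theta')$. Adding the two maximality inequalities gives $S'\le S$. If $S'>0$, both maximizers are interior. As $m_t$ is non-decreasing,
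$$q\theta'S'^{\,q-1}=m_t(S')\le m_t(S)=q\theta S^{q-1},\qquad\text{so that}\qquad\ln\frac{\theta'}\theta\le\ln\frac S{S'}.$$
Hence the preimage by $S_t$ of an interval $[s',s'']\subset(0,\infty)$ has measure at most $\ln(s''/s')$ for $d\theta/\theta$. On $(0,\infty)$, the image of $\mathbf 1_\Theta\,d\theta/\theta$ by $S_t$ is therefore of the form
$$\chi_t(s)\frac{ds}s,\qquad\text{with }0\le\chi_t\le\mathbf 1_{\Gamma_t}.$$

\medskip
\textit{Step 2: a differential inequality.} Let $\Phi(t)=\int_\Theta d(t,\theta)\frac{d\theta}\theta$. For any $t,t'\le\tau$,
$$d(t,\theta)-d(t',\theta)\le(U_t-U_{t'})(S_t(\theta)).$$
Since $U_t(0)=U_{t'}(0)=0$, integration in $\theta$ gives
\begin{equation}
\label{eq:Phi}
\Phi(t)-\Phi(t')\le\int\chi_t\,(U_t-U_{t'})\,\frac{ds}s .
\end{equation}
In particular $|\Phi(t)-\Phi(t')|\le\|U_t-U_{t'}\|_Y$, so $\Phi$ is absolutely continuous by Lemma \ref{lem:flux}. By the same lemma and Lebesgue's theorem for Bochner integrals, $t\mapsto U_t\in Y$ is differentiable at almost every $t$, with derivative $J_t-K_t$. We divide \eqref{eq:Phi} by $t-t'>0$ and let $t'\uparrow t$. Lemmas \ref{lem:contact} and \ref{lem:error} yield, for almost every $t$,
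$$\Phi'(t)\le\int\chi_t\,(J_t-K_t)\,\frac{ds}s\le4\int E_r[f_t]f_t\,dv\le Cr^{2(p-1)}\|f_t\|_{L^p}^p .$$

\medskip
\textit{Step 3: conclusion.} By Lemma \ref{lem:coarse}, $\Phi(0)=0$. Moreover $\Phi(t)\ge\frac\eta{2\Lambda}d(t,\theta_0+2\eta)$. Therefore
$$D(\theta_0+2\eta)\le\frac C\eta\exp\big(-2(p-1)c\,s_*^{-\alpha/2}\big)\le\frac C\eta\,s_*^{2q}=C\eta^{-3}D(\theta_0)^2,$$
as claimed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:morrey}]
Let $\theta_j=(2-2^{-j})\Lambda$ and $\eta_j=2^{-j-2}\Lambda$, so that $\theta_{j+1}=\theta_j+2\eta_j$. Let $y_j=D(\theta_j)/\eta_j$. By Lemma \ref{lem:step},
$$y_j\le s_0^q\quad\Longrightarrow\quad y_{j+1}\le C_24^jy_j^2 .$$
By Lemma \ref{lem:coarse}, $y_0\le C\int_0^\tau\cE(f_t)\,dt$. We can thus choose $\tau>0$, independent of $x$, such that $y_0\le\min(s_0^q,\frac1{4C_2})$. By induction $y_j\le4^{-j}y_0$, and so $D(2\Lambda)=0$.

For $t\le\tau$ and $s\le\frac1{32}$, it follows that $m_t(s)\le U_t(2s)/s\le8\Lambda s^{q-1}$. In other words,
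$$\jap{x}^2f_t\big(B(x,r\jap{x})\big)\le8\Lambda r^{1+\alpha}\qquad\text{for all }x\in\R^3\text{ and }r\le\tfrac16 .$$
The radii $r\in[\frac16,\frac12]$ are handled by covering $B(x,\jap{x}/2)$ with a bounded number of balls $B(y,\jap{y}/6)$ centered in it.
\end{proof}

\section{Uniqueness}
\label{sec:unique}

\subsection{Bounds on the coefficients}

We now show that the bound given by Proposition \ref{prop:morrey} determines the solution.

\begin{prop}
\label{prop:unique}
Let $f$ and $g$ be weak solutions on $[0,\tau]$ with $f_0=g_0$. Suppose that $\sup_{t\le\tau}([f_t]_\alpha+[g_t]_\alpha)<\infty$ for some $\alpha\in(0,\frac13]$. Then $f=g$.
\end{prop}

We omit time indices and write
$$h=f-g,\qquad\bar f=\frac{f+g}2,\qquad A=A[\bar f],\qquad V=V[\bar f],\qquad G=|\cdot|^{-2}*\bar f .$$
Note that $|h|\le2\bar f$ and $|\nabla A|+|\nabla V|\le CG$. Constants may now depend on $f$ and $g$, but not on time. By assumption,
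\begin{equation}
\label{eq:balls}
\bar f(B(v,\rho))\le C\jap{v}^{-3}\rho\,\big(\rho/\jap{v}\big)^\alpha\qquad\text{for }\rho\le\jap{v}/2 .
\end{equation}

\begin{lemma}
\label{lem:coeff}
We have $V\le C$ and $A\ge c\jap{v}^{-3}I$ for some $c>0$. Moreover, for all $\phi\in H^1(\R^3)$ and $\eps>0$,
\begin{align}
\label{eq:trace}
\int\bar f\phi^2&\le C\int\jap{v}^{-3}\big(|\nabla\phi|^2+\phi^2\big),\\
\label{eq:form}
\int\jap{v}^3G^2\phi^2&\le\eps\int\jap{v}^{-3}|\nabla\phi|^2+C_\eps\int\phi^2 .
\end{align}
\end{lemma}

\begin{proof}
The bound on $V(v)=\int_0^\infty\bar f(B(v,\rho))\rho^{-2}d\rho$ follows from \eqref{eq:balls} and $\int\bar f=1$.

For a unit vector $\xi$, we have $\xi\cdot a(v-w)\xi=|v-w|^{-3}\operatorname{dist}(w,v+\R\xi)^2$. Let $R_0$ be such that \eqref{eq:tight} holds for $\bar f$. The points of $B(0,R_0)$ within distance $\rho$ of a line are covered by $C/\rho$ balls of radius $2\rho$. They carry a mass at most $C\rho^\alpha$, which is less than $\frac14$ for a fixed small $\rho$. Hence $\xi\cdot A\xi\ge\frac12\rho^2(|v|+R_0)^{-3}$.

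It is enough to prove the last two inequalities for $\phi\in C_c^\infty$. We start from the classical trace inequality
$$\int\mu\,\phi^2\le\frac1{4\pi}\|V[\mu]\|_{L^\infty}\int|\nabla\phi|^2,\qquad0\le\mu\in L^1.$$
It follows by duality from
$$4\pi\|\zeta\mu\|_{\dot H^{-1}}^2=\iint\frac{\zeta(v)\zeta(w)}{|v-w|}\mu(v)\mu(w)\,dv\,dw\le\|V[\mu]\|_{L^\infty}\int\zeta^2\mu .$$
By \eqref{eq:balls}, the potential of $\mu=\bar f\mathbf 1_{B(y,1)}$ is bounded by $C\jap{y}^{-3}$. A partition of unity at unit scale gives \eqref{eq:trace}.

Finally, let $\rho\le\frac12$, and split $G=G_1+G_2$ into the contributions of $|z|<\rho$ and $|z|\ge\rho$ to the convolution. By \eqref{eq:balls}, $G_2\le C\rho^{-1}\jap{v}^{-2}$, so that $\jap{v}^3G_2^2\le C\rho^{-2}$. By the Cauchy--Schwarz inequality and \eqref{eq:balls},
$$G_1(v)^2\le\int_{|z|<\rho}\frac{\bar f(v-z)}{|z|^{1+\alpha/2}}dz\int_{|z|<\rho}\frac{\bar f(v-z)}{|z|^{3-\alpha/2}}dz\le C\jap{v}^{-3}\rho^{\alpha/2}\int_{|z|<\rho}\frac{\bar f(v-z)}{|z|^{3-\alpha/2}}dz .$$
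Applying \eqref{eq:trace} to the translates $\phi(\cdot+z)$, we obtain
$$\int\jap{v}^3G_1^2\phi^2\le C\rho^\alpha\int\jap{v}^{-3}\big(|\nabla\phi|^2+\phi^2\big).$$
Taking $\rho$ small proves \eqref{eq:form}.
\end{proof}

\subsection{The energy estimate in $\dot H^{-2}$}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
By symmetry of $\cL\varphi$, the difference $h$ satisfies
$$\frac d{dt}\int\varphi h=\mathcal B(\varphi):=\iint\cL\varphi(v,w)\,h(v)\bar f(w)\,dv\,dw .$$
Since $V$ is bounded, $|\mathcal B(\varphi)|\le C\|\nabla^2\varphi\|_{L^\infty}$. We take $\varphi=e^{-i\xi\cdot v}$ and use $h_0=0$. This gives $|\partial_t\hat h|\le C|\xi|^2$ and $|\hat h|\le C\min(1,|\xi|^2)$.

Define $u$ by $\hat u=|\xi|^{-4}\hat h\in L^1$, and let $W=\nabla^2u$. Then $u$ is bounded, $\nabla u\in L^2$ and $W\in L^2$. As $\cE(\bar f)\le C$, both $h$ and $\bar f$ are bounded in $\dot H^{-1}$. Hence $W$ is bounded in $H^1$ uniformly in time, and $\nabla A,\nabla V\in L^2$. From $a=\nabla^2|z|$ and $\Delta^2|z|=-8\pi\delta_0$ we get
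\begin{equation}
\label{eq:potentials}
h=\Delta^2u,\qquad A[h]=-8\pi W,\qquad V[h]=-4\pi\Delta u,\qquad\Delta V=-4\pi\bar f .
\end{equation}
In particular $W$ is bounded.

\medskip
\textit{Step 1: a formula for $\mathcal B$.} Let $\varphi$ be bounded, with $\nabla\varphi\in H^N$ for every $N$. Summing over repeated indices, we claim that
\begin{equation}
\label{eq:B}
\mathcal B(\varphi)=-\int A_{ij}\,\partial_{ijl}\varphi\,\partial_l\Delta u-8\pi\int\bar f\,W:\nabla^2\varphi-\int\big(\partial_l\Delta u\,\partial_lA+4\Xi\big):\nabla^2\varphi,
\end{equation}
where
$$\Xi=\nabla\Delta u\otimes\nabla V+\nabla V\otimes\nabla\Delta u-(\nabla\Delta u\cdot\nabla V)\,I .$$
First replace $h$, $u$ and $\bar f$ by their images under $e^{\delta\Delta}$, which preserves \eqref{eq:potentials}. By definition of $\cL$,
$$\mathcal B(\varphi)=\int\big(hA+\bar fA[h]\big):\nabla^2\varphi+4\int\big(h\nabla V+\bar f\nabla V[h]\big)\cdot\nabla\varphi .$$
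By \eqref{eq:potentials}, $h\nabla V+\bar f\nabla V[h]=\Delta^2u\,\nabla V+\Delta V\,\nabla\Delta u=\nabla\cdot\Xi$. One integration by parts in this term, and one in the term $hA$, give \eqref{eq:B}.

We then let $\delta\to0$. The left-hand side converges by \eqref{eq:Lbound}, because the regularized densities converge in $L^1$ and have uniformly bounded potentials. On the right-hand side, the regularizations of $\nabla\Delta u$, $\nabla A$ and $\nabla V$ converge in $L^2$, and those of $A$ and $W$ converge boundedly almost everywhere. This proves \eqref{eq:B}.

\medskip
\textit{Step 2: the energy inequality.} By Plancherel's and Fubini's theorems,
$$\frac12\frac d{dt}\|e^{\eps\Delta/2}W\|_{L^2}^2=\mathcal B(e^{\eps\Delta}u).$$
By Lemma \ref{lem:coeff}, the right-hand side of \eqref{eq:B} is a bounded linear form of $\nabla^2\varphi\in H^1$, uniformly in time. We may therefore integrate in time and let $\eps\to0$. The second term of \eqref{eq:B} becomes non-positive. Thus $\|W\|_{L^2}^2$ is absolutely continuous, and
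$$\frac12\frac d{dt}\|W\|_{L^2}^2\le-\int A_{ij}\,\partial_jW_{il}\,\partial_nW_{nl}+C\int G|W||\nabla W| .$$
For any matrix field $W\in C_c^\infty$, integration by parts gives
$$\int A_{ij}\big(\partial_jW_{il}\,\partial_nW_{nl}-\partial_nW_{il}\,\partial_jW_{nl}\big)=\int W_{il}\big(\partial_nA_{ij}\,\partial_jW_{nl}-\partial_jA_{ij}\,\partial_nW_{nl}\big).$$
This extends to $W\in H^1$ by \eqref{eq:form}. Our $W$ is a Hessian, so $\partial_nW_{il}=\partial_iW_{nl}$. The lower bound on $A$ now yields
\begin{align*}
\frac12\frac d{dt}\|W\|_{L^2}^2&\le-c\int\jap{v}^{-3}|\nabla W|^2+C\int G|W||\nabla W|\\
&\le-\frac c2\int\jap{v}^{-3}|\nabla W|^2+C\int\jap{v}^3G^2|W|^2\ \le\ C\|W\|_{L^2}^2,
\end{align*}
where the last inequality is \eqref{eq:form}. Since $W$ vanishes at $t=0$, Gronwall's lemma gives $W=0$, and so $h=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique} and Corollary \ref{cor:global}}
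\label{ssec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
The quantity $[f_0]_\alpha$ is non-decreasing in $\alpha$, so it is finite for some $\alpha\le\frac13$. We apply Proposition \ref{prop:morrey} to both solutions, and then Proposition \ref{prop:unique}. This proves the first point.

For the second, let $t_*$ be the supremum of the times $t$ such that $f=g$ on $[0,t]$. By continuity, $f_{t_*}=g_{t_*}$. If $t_*<T$, this density belongs to $\cM$, and the first point applied from time $t_*$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
We first check that \eqref{eq:data} implies $f\in\cM$. Let $B=B(x,r\jap{x})$ with $r\le\frac12$, and let $p_0'<3$ be the conjugate exponent of $p_0$. We have both $f(B)\le C(r\jap{x})^{3/p_0'}$ and $f(B)\le C\jap{x}^{-k}$. For small $\alpha$, we take their geometric mean with weight $\lambda=(1+\alpha)p_0'/3<1$ on the first bound:
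$$f(B)\le Cr^{1+\alpha}\jap{x}^{1+\alpha-k(1-\lambda)}.$$
The condition on $k$ reads $k(1-p_0'/3)>3$. The last exponent is thus less than $-2$ when $\alpha$ is small.

Note that \eqref{eq:data} forces $k>6$ and implies that the entropy is finite. We use two known results.
\begin{itemize}
\item For initial data with finite entropy and a moment of order $k>6$, approximation by smooth solutions produces a global H-solution $g$ which, for every $t>0$, is smooth and has finite Fisher information $4\int|\nabla\sqrt{g_t}|^2$. See \cite{Ji,DGGL}, which build on \cite{GS}, and \cite[Theorem 1.2]{GGL} for data with finite Fisher information.
\item The moment of order $k$ of an H-solution stays finite if it is finite initially \cite{CDH}.
\end{itemize}
By \cite{Des} and \eqref{eq:Hsol}, $g$ is a weak solution in $L^2_{\rm loc}([0,\infty),L^{6/5})$. For $t>0$, the Sobolev inequality shows that $g_t$ satisfies \eqref{eq:data} with $p_0=3$. Hence $g_t\in\cM$ for all $t\ge0$, and Theorem \ref{thm:unique} applies on every $[0,T]$.
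\end{proof}

\section{Flexibility below the threshold}
\label{sec:flex}

\subsection{Setup and building blocks}

A bump of width $\ell$ and height $\ell^{-5/2}$ is small in $L^p$ exactly when $p<6/5$, while its Coulomb energy does not depend on $\ell$. If the bump is not isotropic, its internal collisions act on test functions as a traceless second-order operator at one point. We use such bumps to cancel any error compatible with the conservation laws.

Let $X$ be the Hilbert space of functions $\varphi$ such that
$$\|\varphi\|_X^2=\sum_{|\beta|\le4}\int\jap{v}^{-8}|\partial^\beta\varphi|^2<\infty .$$
It contains $C_c^\infty$, as well as the collision invariants $(\pi_0,\dots,\pi_4)=(1,v_1,v_2,v_3,|v|^2)$. By Sobolev embedding, $X$ embeds in $C^{2,1/2}_{\rm loc}$, and
\begin{equation}
\label{eq:X}
|\varphi(v)|\le C\jap{v}^4\|\varphi\|_X,\qquad|\cL\varphi(v,w)|\le C\,\frac{\jap{v}^4\jap{w}^4}{|v-w|}\|\varphi\|_X .
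\end{equation}
Let $X_0^*\subset X^*$ be the annihilator of the collision invariants. For $x\in\R^3$ and a unit vector $e$, define $\mathcal D_{x,e}\in X_0^*$ by
$$\langle\mathcal D_{x,e},\varphi\rangle=(I-3e\otimes e):\nabla^2\varphi(x).$$

\begin{lemma}
\label{lem:dense}
Finite combinations of the $\mathcal D_{x,e}$ with non-negative coefficients are dense in $X_0^*$.
\end{lemma}

\begin{proof}
Let $N$ be a traceless symmetric matrix, with eigenvalues $\nu_i$ and orthonormal eigenvectors $e_i$. Then
$$N=\frac13\sum_{i=1}^3\big(\|N\|-\nu_i\big)(I-3e_i\otimes e_i),$$
with non-negative coefficients. The combinations in the statement therefore form a linear subspace. If $\varphi\in X$ is annihilated by this subspace, then $\nabla^2\varphi=\lambda I$ for some function $\lambda$. For $i\ne j$ we have $\partial_j\lambda=\partial_i(\partial_{ij}\varphi)=0$. So $\lambda$ is constant, and $\varphi$ is a combination of the $\pi_j$. Since $X$ is reflexive, the Hahn--Banach theorem concludes.
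\end{proof}

If $\varphi$ is a quadratic polynomial and $z=v-w$, then
\begin{equation}
\label{eq:quadratic}
\frac12\cL\varphi(v,w)=\frac1{|z|}\Big(I-3\frac{z\otimes z}{|z|^2}\Big):\nabla^2\varphi .
\end{equation}
In particular $\cL\pi_j=0$. Let $\psi\ge0$ be a non-zero smooth radial function supported in $B(0,\frac1{10})$, and let $\psi_e=\psi(\cdot-\frac e2)+\psi(\cdot+\frac e2)$. The following matrix is symmetric, traceless and invariant under rotations around $e$. Hence
\begin{equation}
\label{eq:block}
\iint_{|z|>\eps}\frac1{|z|}\Big(I-3\frac{z\otimes z}{|z|^2}\Big)\psi_e(v)\psi_e(w)\,dv\,dw=\vartheta(\eps)\,(I-3e\otimes e),
\end{equation}
for a bounded function $\vartheta$ on $[0,\infty)$ which does not depend on $e$. The interaction of each half of $\psi_e$ with itself vanishes by radial symmetry. Between the two halves we have $3(z\cdot e)^2>|z|^2$. Contracting \eqref{eq:block} with $e\otimes e$ thus gives $\vartheta(0)>0$. We normalize $\psi$ so that $\vartheta(0)=1$, and we set $C_0=\sup|\vartheta|$.

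\subsection{The iteration}

We call \emph{path} a curve $g$ which satisfies the assumptions of Theorem \ref{thm:flex}. Its residual
$$\cR(g)=\partial_tg-Q_0(g)$$
belongs to $C([0,T],X_0^*)$. We denote by $\|\cdot\|_*$ the norm of $L^1([0,T],X^*)$, and by $\cE_\omega$ the energy with kernel $\omega(|z|)/|z|$.

\begin{lemma}
\label{lem:iterate}
Let $g$ be a path and let $0<\delta<\frac15$. There exists a path $\tilde g\ge(1-\delta)g$, equal to $g$ at times $0$ and $T$, such that
\begin{gather}
\label{eq:it1}
\|\cR(\tilde g)\|_*\le\delta,\qquad\sup_{\eps\ge0}\|Q_\eps(\tilde g)-Q_\eps(g)\|_*\le C_0\big(\|\cR(g)\|_*+\delta\big),\\
\label{eq:it2}
\|\jap{v}^4(\tilde g-g)\|_{C^1([0,T],L^p)}\le\delta\qquad\text{for }1\le p\le\tfrac65-\delta,\\
\label{eq:it3}
\sup_t\big(\cE_\omega(\tilde g_t)-\cE_\omega(g_t)\big)\le\delta,\qquad\|H(\tilde g)-H(g)\|_{C^1([0,T])}\le\delta .
\end{gather}
\end{lemma}

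\begin{proof}
\textit{Step 1: the perturbation.} We approximate $\cR(g)$ by a step function of time, apply Lemma \ref{lem:dense} to its values, and smooth the coefficients. This gives finitely many points $x_i$, unit vectors $e_i$ and non-negative functions $c_i\in C_c^\infty((0,T))$ such that
$$\|\cR(g)-\Sigma\|_*\le\frac\delta2,\qquad\text{where }\Sigma_t=\sum_ic_i(t)^2\,\mathcal D_{x_i,e_i}.$$
The map $x\mapsto\mathcal D_{x,e}$ is continuous into $X^*$, so we may take the $x_i$ distinct. Fix $\zeta_0,\dots,\zeta_4\in C_c^\infty(\R^3)$ with $\int\zeta_i\pi_j=\delta_{ij}$. For small $\ell>0$, we set
$$b_t(v)=\ell^{-5/2}\sum_ic_i(t)\,\psi_{e_i}\Big(\frac{v-x_i}\ell\Big),\qquad\tilde b_t=\sum_{j=0}^4\Big(\int\pi_jb_t\Big)\zeta_j,\qquad\tilde g=g+b-\tilde b .$$
Below, the implied constants depend on all these choices, but not on $\ell$, $t$ or $\eps$.

The functions $b_t$ and $\tilde b_t$ are supported in a fixed compact set $\mathcal K$, on which $g$ is bounded below. The norm of $b$ in $C^1([0,T],L^p)$ is $O(\ell^{3/p-5/2})$. Hence $\tilde b$ and $\partial_t\tilde b$ are uniformly $O(\ell^{1/2})$. Since $b\ge0$, for small $\ell$ we have $\tilde g\ge(1-\delta)g$ as well as \eqref{eq:it2}. By construction $\tilde g$ is a path, with the same endpoints and conserved quantities as $g$.

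\medskip
\textit{Step 2: the collision term.} We expand the quadratic expression $Q_\eps(\tilde g)$ and use \eqref{eq:X}. The smooth part satisfies $Q_\eps(g-\tilde b)=Q_\eps(g)+O(\ell^{1/2})$ in $X^*$. Each bump has mass $O(\ell^{1/2})$. Its interaction with $g-\tilde b$ is thus $O(\ell^{1/2})$, and its interaction with a bump centered at another point is $O(\ell)$.

There remains the interaction of the $i$-th bump with itself. We replace $\varphi$ by its second-order Taylor polynomial at $x_i$. On $B(x_i,\ell)$ this changes the Hessian by $O(\ell^{1/2})\|\varphi\|_X$. The Coulomb energy of the bump is $O(1)$, so by \eqref{eq:Lbound} the error is $O(\ell^{1/2})\|\varphi\|_X$. For the polynomial we use \eqref{eq:quadratic}, \eqref{eq:block} and a change of variables. We find
\begin{equation}
\label{eq:expansion}
Q_\eps(\tilde g_t)=Q_\eps(g_t)+\vartheta(\eps/\ell)\,\Sigma_t+O(\ell^{1/2})\qquad\text{in }X^* .
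\end{equation}
This gives the second bound in \eqref{eq:it1} for small $\ell$. Moreover $\partial_t(\tilde g-g)=O(\ell^{1/2})$ in $X^*$. Taking $\eps=0$ in \eqref{eq:expansion}, we get $\cR(\tilde g)=\cR(g)-\Sigma+O(\ell^{1/2})$, which gives the first bound.

\medskip
\textit{Step 3: energy and entropy.} The same expansion shows that
$$\cE_\omega(\tilde g_t)-\cE_\omega(g_t)=O(\ell^{1/2})+O\Big(\sup_{r\le2\ell}\omega(r)\Big).$$
The function $\tilde g\ln\tilde g-g\ln g$ vanishes outside $\mathcal K$. This function and its time derivative are $O(\ell^{-5/2}\ln\frac1\ell)$ on the balls $B(x_i,\ell)$, whose volume is $O(\ell^3)$. They are $O(\ell^{1/2})$ on the rest of $\mathcal K$. Thus \eqref{eq:it3} holds for small $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
We may assume $\delta<\frac15$. Let $g^0=g$. For $n\ge1$, let $g^n$ be obtained from $g^{n-1}$ by Lemma \ref{lem:iterate}, with parameter $\delta_n=2^{-n}\delta$. By \eqref{eq:it2}, there is $f$ such that $\jap{v}^4g^n\to\jap{v}^4f$ in $C^1([0,T],L^p)$ for every $1\le p<\frac65$. The limit satisfies $f\ge(1-\delta)g>0$ and $\|f_t-g_t\|_{L^1}\le\delta$. It has the same endpoints and conserved quantities as $g$.

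The bound on $\cE_\omega(f_t)$ follows from \eqref{eq:it3} and Fatou's lemma. The convergence in these weighted spaces implies $H(g^n_t)\to H(f_t)$ for each $t$, so \eqref{eq:it3} also gives the statement on the entropy.

It remains to check the equation. For fixed $\eps>0$, \eqref{eq:X} gives $\|Q_\eps(g^n)-Q_\eps(f)\|_*\to0$. Summing \eqref{eq:it1}, we obtain for $n\ge1$
$$\sup_{\eps>0}\|Q_\eps(f)-Q_\eps(g^n)\|_*\le C_0\sum_{j\ge n}(\delta_j+\delta_{j+1})=3C_0\delta_n .$$
For fixed $n$, the function $g^n$ is smooth in $v$ and rapidly decaying, so $\|Q_\eps(g^n)-Q_0(g^n)\|_*\to0$ as $\eps\to0$. Therefore
$$\limsup_{\eps\to0}\|\partial_tf-Q_\eps(f)\|_*\le\|\partial_t(f-g^n)\|_*+\|\cR(g^n)\|_*+3C_0\delta_n .$$
The right-hand side tends to $0$ as $n\to\infty$. Hence $Q_\eps(f)\to\partial_tf$ in $L^1([0,T],X^*)$, and $f$ is a principal value solution.
\end{proof}

\end{document}
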